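\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dG}{\check{G}}
\newcommand{\dg}{\check{\mathfrak{g}}}
\newcommand{\dt}{\check{\mathfrak{t}}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sI}{\mathsf{I}}
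\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Sph}{\mathsf{Sph}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Whit}{\mathsf{Whit}}
\newcommand{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Disk}{Disk}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The factorizable derived Satake equivalence over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
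We identify the spherical Hecke category of a complex reductive group, with integer coefficients, with the $\EE_2$-center of the derived category of representations of the dual group. No primes are excluded. The equivalence respects convolution and fusion on every smooth curve, and in particular it is $\EE_3$-monoidal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{What does this paper do?}

Campbell and Raskin \cite[Theorem 6.6.1]{CR} proved the derived geometric Satake theorem in factorizable form, for D-modules in characteristic zero. We take up the same problem for constructible sheaves, with two goals:
\begin{itemize}
\item Allow integer coefficients and fields of any characteristic, including bad primes and torsion primes.
\item Prove the theorem as an equivalence of $\EE_3$-categories.
\end{itemize}

Let $G$ be a complex connected reductive group, and let $\Lambda$ be a commutative noetherian ring of finite global dimension. Let $\Sph_G$ be the category of $\fL^+G$-equivariant constructible complexes of $\Lambda$-modules on the affine Grassmannian. Let $\dG$ be the split dual group over $\Lambda$, and let $\Rep(\dG)$ be the bounded derived category of its representations on finitely generated modules. We write $\Omega\dG=1\times_{\dG}1$ for the derived self-intersection of the identity.

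\begin{theorem}\label{main}
On every smooth complex curve there is a t-exact equivalence of monoidal factorization categories
\[ \Sat_G:\Sph_G\xrightarrow{\ \sim\ }\fZ(\Rep(\dG)), \]
where $\fZ$ denotes the center. It extends the Mirkovi\'c--Vilonen equivalence. At a point it is an equivalence of $\EE_3$-categories
\[ \Sph_G\simeq Z_{\EE_2}(\Rep(\dG))\simeq\Coh(\Omega\dG/\dG). \]
\end{theorem}

Factorization categories are understood in the topological sense of \S\ref{ss:notation}. The commutativity constraint of $\Sph_G$ carries the usual sign correction (\S\ref{ss:heart}). All the categories in the theorem are small, and the renormalized version follows by ind-completion.

\subsection{Applications}

The theorem describes all extensions between spherical perverse sheaves in terms of the dual group.

\begin{corollary}\label{cor}
Let $V,V'$ be representations of $\dG$ on finite projective $\Lambda$-modules, viewed as perverse sheaves. There is a spectral sequence
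\[ \Ext^i_{\dG}(V,V'\otimes\Sym^j\dg)\Longrightarrow\Ext^{i+2j}_{\Sph_G}(V,V'). \]
In particular, $H^i(\dG,\Sym^j\dg)\Rightarrow H^{i+2j}(BG;\Lambda)$, also when the torsion primes of $G$ are not invertible.
\end{corollary}

The possibility of studying $H^*(BG;\FF_p)$ through derived Satake is the subject of a lecture of Kubrak \cite{Ku}.

\subsection{Earlier work}

In characteristic zero, the monoidal equivalence at a point is due to Bezrukavnikov and Finkelberg \cite{BF}, and the factorizable one to Campbell and Raskin \cite{CR}. Nocera \cite{No} constructed an $\EE_3$-structure on $\Sph_G$ and recorded the $\EE_3$-equivalence as an expectation. We know of no earlier proof of it, even for $\Lambda=\CC$.

With other coefficients, Zhu \cite{Zh} computed certain morphisms over the integers. Riche \cite{Ri} proved a version for the mixed derived category, which is built from parity sheaves, under assumptions on the characteristic. Arinkin and Bezrukavnikov have announced work in progress \cite{Ar} on the modular equivalence at a point, to be deduced from the abelian one using Iwahori--Whittaker sheaves. The modular statement at a point and that idea should be credited to them. We have not seen a written proof, and their argument may overlap with ours.

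\subsection{The strategy}

We construct the functor by the method of Gaitsgory and Lurie, as explained in \cite[\S1.3]{CR}. The spherical category acts on the Whittaker category, which is $\Rep(\dG)$, so it maps to the center of the latter.

To prove that the functor is an equivalence, \cite{CR} uses Ginzburg's computation of an Ext-algebra and Chevalley's restriction theorem. These are not available at all primes. We work instead with the Koszul dual object. This is a bounded complex $\cA$ in $\Sph_G$, and we must show that its cohomology is $\bigwedge^*\dg$. There are three steps.
\begin{enumerate}
\item Artin's vanishing theorem places $\cA$ in perverse degrees $[0,\dim G]$.
\item A monodromy computation on an open Schubert cell shows that the degree one cohomology of $\cA$ maps onto $\dg$. The prime $2$ needs an extra argument in one family of groups.
\item An argument in the style of the Hopf--Samelson theorem shows that the products of these degree one classes leave no room for anything else.
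\end{enumerate}

Some limits should be stated. The paper \cite{CR} also treats proper parabolic subgroups, and we do not prove an integral version of that result. Our theorem concerns Betti sheaves, so it does not formally contain the D-module theorem. Finally, we construct the fusion structure directly, and we do not compare our model with that of \cite{No}.

\subsection{Notation and conventions}\label{ss:notation}

Fix a pinning of $G$, with Borel subgroup $B=TN$ and opposite Borel subgroup $B^-$. Put $r=\dim T$ and $d=\dim G$. Let $\bX=X_*(T)$, let $\check\Phi\subset\bX$ be the set of roots of $\dG$, and let $\rho$ be the half-sum of the positive ones. We write $\Gr^\lambda$ for the Schubert cell through $t^\lambda$, and $\delta$ for the unit of $\Sph_G$.

Categories are $\infty$-categories and functors are derived. Restriction of sheaves means $*$-restriction and is often left implicit. \emph{We take $\Lambda=\ZZ$ until \S\ref{ss:coeff}.}

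By \cite{MV}, the perverse heart of $\Sph_G$ is the heart of $\Rep(\dG)$. The Weyl module $\Delta_\lambda$ corresponds to $\cJ_\lambda={}^pH^0(j_{\lambda!}\ZZ[\dim\Gr^\lambda])$, compatibly with change of coefficients. For a perverse sheaf supported on $\overline{\Gr}{}^\mu$, the $\mu$-weight space is the stalk at $t^\mu$, up to shift. The Weyl modules generate $\Rep(\dG)$ as a thick subcategory. By Kempf's theorem, $\Hom(\Delta_\lambda,\ZZ)$ is $\ZZ$ for $\lambda=0$ and vanishes otherwise \cite{Ja}.

Fix a smooth complex curve $X$. A \emph{disc} is an open subset homeomorphic to $\RR^2$, and $\Disk(X)$ is the operad of disjoint inclusions of discs. A \emph{factorization category} is a $\Disk(X)$-algebra in small, idempotent complete, stable $\Lambda$-linear categories which sends inclusions of discs to equivalences. By \cite[Theorem 5.4.5.9]{HA}, this is a local system of $\EE_2$-categories on $X$, twisted by the tangent bundle. A \emph{monoidal} factorization category is an associative algebra in these, and its fibers are $\EE_3$-categories \cite[Theorem 5.1.2.2]{HA}.

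The center of a factorization category is the universal monoidal factorization category acting on it. Its fibers are the $\EE_2$-centers of \cite[\S5.3.1]{HA}. A symmetric monoidal category, such as $\Rep(\dG)$, defines a constant factorization category.

\section{The spherical category and fusion}\label{s:fusion}

In this section we make $\Sph_G$ into a monoidal factorization category. The construction also provides a module, made of sheaves on the Grassmannian, which will be used in \S\ref{s:whit}.

\subsection{Loop groups of discs}

As in \cite[\S6.1]{CR}, choose a square root of $\Omega^1_X$ and twist $G$ and $N$ by the $T$-bundle $\rho(\Omega^1_X)$. A \emph{coordinate} on a disc $U$ is a biholomorphism $t$ onto a convex open subset of $\CC$, together with a square root of $dt$. Every disc has one, and it trivializes the twist.

For $V\subset U$ open, let $\fL(V,U)$ be the group of sections of $G$ which are meromorphic on $U$ and regular off a finite subset of $V$. We view it as a condensed group. The matrix entries of a continuous family are fractions $f/p$, where $f$ is a continuous family of holomorphic functions and $p$ is a continuous family of monic polynomials with roots in $V$. Put
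\[ \fL^+(U)=\fL(\varnothing,U),\qquad \Gr(U)=\fL(U,U)/\fL^+(U),\qquad \cH(U)=\fL^+(U)\backslash\Gr(U). \]

As a set, $\Gr(U)$ is the restricted product of the affine Grassmannians at the points of $U$. It is the union of its \emph{bounded pieces}. These are the images of finite unions of Beilinson--Drinfeld Schubert varieties over $K^n$, for closed round discs $K$ in a coordinate. A bounded piece is the quotient of a compact semialgebraic set by a closed semialgebraic equivalence relation, so it is compact and semialgebraic \cite{Br}. If $V$ is a disjoint union of discs $U_i$, then gluing of bundles gives
\begin{equation}\label{glue}
\fL(V,U)/\fL^+(U)=\prod_i\Gr(U_i).
\end{equation}

We use the formalism of sheaves on condensed groupoids from \cite{HM}. On finite-dimensional locally compact spaces it is the usual one.

Suppose $0\in U$. The homotopy $g(t)\mapsto g(st)$, for $s\in[0,1]$, contracts the kernel of evaluation $\fL^+(U)\to G$. Hence \emph{sheaves on $\cH(U)$ form a full subcategory of the $G$-equivariant sheaves on $\Gr(U)$.}

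\subsection{Convolution and fusion}

Let $U_1,\dots,U_k\subset U$ be disjoint discs with union $V$. Let
\[ \cH_m(V,U)=\fL^+(U)^{m+1}\backslash\fL(V,U)^m \]
be the stack of chains of $m$ modifications, within $V$, of $G$-bundles on $U$. Let $\Gr_m(V,U)$ be the stack of chains of $m+1$ modifications starting from the trivial bundle. Restricting the steps of a chain to the $U_i$, and composing the steps, gives correspondences
\begin{gather*}
\prod_i\cH(U_i)^m\longleftarrow\cH_m(V,U)\longrightarrow\cH(U),\\
\prod_i\bigl(\Gr(U_i)\times\cH(U_i)^m\bigr)\longleftarrow\Gr_m(V,U)\longrightarrow\Gr(U).
\end{gather*}
The quotient groupoids in the middle are strictly functorial in $m$, $V$ and $U$. Concatenation of chains and \eqref{glue} identify a composite of these correspondences with another of the same form. So $U\mapsto(\cH(U),\Gr(U))$ is a $\Disk(X)$-algebra in pairs consisting of an associative algebra and a right module in correspondences.

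The right-hand maps are proper on bounded pieces. We apply pullback and proper pushforward with bounds on the supports, and pass to the colimit over the bounds. This gives a $\Disk(X)$-algebra in pairs consisting of a monoidal category and a right module category.

The monoidal category consists of the sheaves on $\cH(U)$ with bounded support. The module is the presentable category $\sG(U)$, defined as the colimit of the categories of all sheaves on the bounded pieces of $\Gr(U)$. We call the monoidal operation $\star$ \emph{convolution}, and the operations of $\Disk(X)$ \emph{fusion}.

\subsection{Local constancy}

Fix a coordinate on $U$. Consider the stack of points $x_1,\dots,x_n\in U$ together with a chain whose $i$th modification occurs at $x_i$. Using the parameters $t-t(x_i)$, objects $F_1,\dots,F_n$ of $\Sph_G$ define a sheaf $\cF$ on it. For a compactly supported, subanalytically constructible complex $\cK$ on $U^n$, let
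\[ E(F_1,\dots,F_n;\cK) \]
be the pushforward of $\cF\otimes\cK$ to $\cH(U)$. Its isomorphism class does not depend on the coordinate. Indeed, $U$ is contractible, and changes of coordinate form a connected group which preserves the Schubert cells.

Let $\sC(U)$ be the thick subcategory generated by these objects. Let $\sI(U)$ be the thick subcategory generated by those with $\Gamma(U^n,\cK)=0$. We have
\[ E(F_\bullet;\cK)\star E(F'_\bullet;\cK')=E(F_\bullet,F'_\bullet;\cK\boxtimes\cK'). \]
An inclusion of discs extends $\cK$ by zero, and the fusion of several objects is isomorphic to the convolution of their images. So all the operations preserve $\sC$, and $\sI$ is an ideal for them. The Verdier quotients
\[ \Sph_G(U):=\sC(U)/\sI(U) \]
therefore form a $\Disk(X)$-algebra in monoidal categories. For $x\in U$ there is a monoidal functor $i_x:\Sph_G\to\sC(U)$, given by $i_xF=E(F;\delta_x)$.

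\begin{proposition}\label{lc}
For every $x\in U$, the functor $i_x$ induces an equivalence $\Sph_G\to\Sph_G(U)$. Hence $U\mapsto\Sph_G(U)$ is a monoidal factorization category.
\end{proposition}

We may assume that $t(x)=0$. The proposition then follows from the next lemma, which makes $\Sp$ an inverse.

\begin{lemma}\label{cyl}
There are exact functors $\Cyl:\sC(U)\to\sC(U)$ and $\Sp:\sC(U)\to\Sph_G$, and natural maps
\[ M\longleftarrow\Cyl(M)\longrightarrow i_0\Sp(M) \]
whose cones lie in $\sI(U)$. Both maps are isomorphisms if $M=i_0F$. The functor $\Sp$ annihilates $\sI(U)$.
\end{lemma}

\begin{proof}
We work with $G$-equivariant sheaves. For $s\in(0,1]$, let $d_s$ be the dilation of $\Gr(U)$ which moves a modification at $x$ to $sx$. Let $\widetilde M$ be the $*$-pushforward of $\ZZ\boxtimes M$ along
\[ (0,1]\times\Gr(U)\longrightarrow[0,1]\times\Gr(U),\qquad (s,y)\mapsto(s,d_sy). \]
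Let $\Cyl(M)$ be the pushforward of $\widetilde M$ to $\Gr(U)$, and let $i_0\Sp(M)$ be its restriction to $s=0$. Restriction to $s=1$ and to $s=0$ gives the two maps.

It suffices to check the assertions for $M=E(F_\bullet;\cK)$. Let $Z\to U^n$ be the space of chains as above, starting from the trivial bundle. The pair $(Z,\cF)$ is locally a product over $U^n$. Pull it back along
\[ h:[0,1]\times U^n\to U^n,\qquad h(s,x)=sx, \]
and put $\widetilde\cF=\cF\otimes(\ZZ\boxtimes\cK)$.

Spherical complexes are equivariant for positive real dilations of the parameter. So over $s>0$, dilation identifies $\widetilde\cF$ with $\ZZ\boxtimes(\cF\otimes\cK)$ on $(0,1]\times Z$. By the local product structure, $\widetilde\cF$ is the $*$-extension of its restriction to $s>0$. Its pushforward to $[0,1]\times\Gr(U)$, which is proper on the support, is therefore $\widetilde M$. We obtain
\begin{equation}\label{cylformula}
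\Cyl(M)=E(F_\bullet;h_*(\ZZ\boxtimes\cK)),\qquad \Sp(M)=\Gamma(\cK)\otimes F_1\star\dots\star F_n.
\end{equation}
The two maps are induced by
\[ \cK\longleftarrow h_*(\ZZ\boxtimes\cK)\longrightarrow\Gamma(\cK)\otimes\delta_0. \]
These are isomorphisms on global sections, and they are isomorphisms of sheaves if $\cK=\delta_0$.
\end{proof}

\subsection{The heart}\label{ss:heart}

The perverse sheaves which correspond to torsion-free representations form ordinary categories, stable under all the operations. An $\EE_3$-structure on an ordinary category is symmetric monoidal, so we get a local system of symmetric monoidal categories on $X$. It is constant, because spherical perverse sheaves are equivariant for changes of coordinate \cite[\S2]{MV}.

Its commutativity constraint is the fusion constraint of \cite[\S5]{MV}. Indeed, that constraint comes from extending the exchange isomorphism across the diagonal of $U^2$. The extension exchanges the two arguments of $E(F_1,F_2;\cK)$, naturally in $\cK$, so it also computes the constraint in $\Sph_G(U)$.

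As in \cite[\S6]{MV}, this constraint must be corrected by a sign. Grade $\Sph_G$ by the parity of $\dim\Gr^\lambda$. Replace it by the part of total degree zero in its tensor product with perfect complexes of super-modules. The underlying monoidal category and the neutral component are unchanged. We keep the notation $\Sph_G$.

Passing to bounded complexes modulo acyclic ones, we obtain a t-exact morphism of monoidal factorization categories
\[ \iota:\Rep(\dG)\longrightarrow\Sph_G. \]
It is an equivalence on hearts, so its image generates the target.

\section{The Whittaker algebra}\label{s:whit}

Here we construct the algebra whose modules form the Whittaker category, and we bound its cohomological amplitude.

\subsection{Statement}

An \emph{associative factorization algebra} in $\Sph_G$ is a lift of $U\mapsto\Sph_G(U)$ to a locally constant $\Disk(X)$-algebra in pairs consisting of a monoidal category and an associative algebra in it. Its fibers are $\EE_3$-algebras.

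\begin{theorem}\label{whit}
There is an associative factorization algebra $\cA$ in $\Sph_G$ whose fibers have the following properties.
\begin{enumerate}[(i)]
\item For $V\in\Rep(\dG)$, the unit $\delta\to\cA$ induces an isomorphism $\Hom(V,\ZZ)\to\Hom(\iota V,\cA)$.
\item For every prime $\ell$, the complex $\cA\otimes\FF_\ell$ lies in perverse degrees $\le d$.
\end{enumerate}
\end{theorem}

There is no exponential local system in the Betti setting. We use closed half-lines in its place, following Tamarkin \cite{Ta}. This is a real form of the Kirillov model \cite{Ga}.

\subsection{The Whittaker quotient}

Let $\fL N(U)\subset\fL(U,U)$ be the subgroup of $N$-valued sections. Because of the twist, the simple root coordinates of its elements are meromorphic $1$-forms. Let $\chi$ be the sum of all their residues, and let $\psi=\operatorname{Re}\chi$.

The orbits of $\fL N(U)$ on $\Gr(U)$ are the locally closed subsets $S^D$ through the points
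\[ t^D=\prod_x(t-t(x))^{D_x}, \]
where $D$ is an $\bX$-valued divisor. The orbit maps have continuous sections, given by principal parts.

Call $D$ \emph{dominant} if every $D_x$ is. In that case $\psi$ vanishes on the stabilizer of $t^D$, so it defines a function $\psi$ on $S^D$. Otherwise, the stabilizer of any point of $S^D$ contains a one-parameter subgroup on which $\psi$ is nonzero.

Since $\Gamma_c([a,\infty),\ZZ)=0$, we have the following cancellation principle.
\begin{quote}
$(*)$ If $\RR$ acts on $Y$, translating a real function $f$ nontrivially, and $M$ is an equivariant sheaf, then $\Gamma_c(\{f\ge a\},M)=0$.
\end{quote}

For $D$ dominant and $a\in\RR$, define colimit-preserving functors on $\sG(U)$ by
\[ c_{D,a}(M)=\Gamma_c(S^D\cap\{\psi\ge a\},M),\qquad c=c_{0,0}. \]
Let $\sN(U)$ be their common kernel.

\begin{lemma}\label{ideal}
The subcategories $\sN(U)$ form an ideal for fusion, and they are stable under the action of $\sC(U)$.
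\end{lemma}

\begin{proof}
The formulas below commute with colimits, so they apply to all objects of $\sG$.

The intersection of $S^D$ with $\prod\Gr(U_i)$ is either empty or a product $\prod S^{D_i}$, on which $\psi$ is the sum of the functions $\psi_i$. Suppose $M_1\in\sN(U_1)$. We compute $c_{D,a}(M_1\boxtimes\dots\boxtimes M_k)$ by integrating over the first factor first. Each stalk of the result contains a tensor factor $c_{D_1,a'}(M_1)=0$. This proves the first assertion.

Now let $M\in\sN(U)$. By base change, $c_{D,a}(M\star E(F_\bullet;\cK))$ is the cohomology of a sheaf on $U^n$ with stalks
\[ \cK_x\otimes c_{D,a}(M\star i_{x_1}F_1\star\dots\star i_{x_n}F_n). \]
So it suffices to show that $c_{D,a}(M\star i_xF)=0$.

This complex is the compactly supported cohomology of a sheaf $M(y)\otimes F(y,z)$. It lives on the space of pairs $(y,z)$ which agree away from $x$, with $z\in S^D$ and $\psi(z)\ge a$. Stratify this space by the orbit $S^{D'}$ containing $y$. Finitely many $D'$ occur.

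If $D'$ is not dominant, fix $y$ and integrate over $z$. The result vanishes by $(*)$, applied to the stabilizer of $y$.

If $D'$ is dominant, write $y=n(y)t^{D'}$ using a continuous section, and put $z=n(y)z'$. In the variables $(y,z')$ the sheaf is an external product with first factor $M$, and $\psi(z)=\psi(y)+\psi(z')$. Integrating over $y$ first gives stalks which contain a factor $c_{D',a'}(M)=0$.
\end{proof}

Thus the quotients $\sG(U)/\sN(U)$ form a $\Disk(X)$-algebra of $\sC(U)$-module categories. Its unit $w$ is the image of the skyscraper $\delta$ at the base point. The functor $c$ descends to the quotient, and $c(w)=\ZZ$.

\begin{lemma}\label{hom}
For $M\in\sG(U)/\sN(U)$, the functor $c$ induces an isomorphism $\Hom(M,w)\to c(M)^\vee$.
\end{lemma}

\begin{proof}
For a bounded piece $Y$, let $j$ be the inclusion of $Y^+=Y\cap S^0\cap\{\psi\ge0\}$ into $Y$. The functor $c(-)^\vee$ on $\sG(U)$ is represented by
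\[ \cP=\operatorname*{colim}_Y\,j_*\omega_{Y^+}. \]
This object is right orthogonal to $\sN(U)$. It is therefore enough to show that the canonical map $\delta\to\cP$ is an isomorphism after applying each $c_{D,a}$.

The closure of $S^0$ meets $S^D$ only if all $D_x\le0$. For dominant $D$ this forces $D=0$. Next, $c_{0,a}(j_*\omega_{Y^+})$ is the homology of the pair $(Y^+,Y^+\cap\{\psi<a\})$.

As $s\to0^+$, the action of $2\rho(s)$ contracts $Y^+$ to the base point and multiplies $\psi$ by $s^2$. So $Y^+$ is contractible. The subspace is empty for $a\le0$ and contractible for $a>0$. The homology is accordingly $\ZZ$, generated by the base point, or zero. The same is true of $c_{0,a}(\delta)$.
\end{proof}

\subsection{Construction of the algebra}

Let $\cA'(U)\in\Ind(\sC(U))$ be the inner endomorphism algebra of $w$. By Lemma \ref{hom}, it represents $M\mapsto c(M)^\vee$.

The functor which sends a presentable monoidal category with an algebra to the pointed category of modules is symmetric monoidal. Its right adjoint takes inner endomorphisms \cite[Theorems 4.8.5.11 and 4.8.5.16]{HA}, and is therefore lax symmetric monoidal. So the pairs $(\Ind(\sC(U)),\cA'(U))$ form a $\Disk(X)$-algebra. Let $\cA(U)$ be the image of $\cA'(U)$ in $\Ind(\Sph_G(U))$.

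\begin{lemma}\label{represent}
For $x\in U$ and $F\in\Sph_G$, the map $c(i_xF)^\vee\to\Hom(i_xF,\cA(U))$ is an isomorphism.
\end{lemma}

\begin{proof}
Assume $t(x)=0$, and use the notation from the proof of Lemma \ref{cyl}. The dilation $d_s$ preserves $S^0$ and multiplies $\psi$ by $s$. So applying $c$ fiberwise to $\widetilde M$ gives a sheaf on $[0,1]$ which is constant on $(0,1]$. The cohomology of such a sheaf is its stalk at $0$. Hence
\[ c(\Cyl M)=c(i_0\Sp M), \]
and $c\circ\Cyl$ annihilates $\sI(U)$.

The target of the map in the lemma is the filtered colimit of $c(M)^\vee$ over morphisms $M\to i_0F$ with cone in $\sI(U)$. Each such morphism can be refined to $\Cyl(M)\to M\to i_0F$. This composite equals $\Cyl(M)\to\Cyl(i_0F)\simeq i_0F$, which is an isomorphism after applying $c$. The lemma follows.
\end{proof}

The functor $c$ is compatible with inclusions of discs, so the $\cA(U)$ are locally constant. We have constructed an associative factorization algebra $\cA$ in $\Ind(\Sph_G)$ with
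\begin{equation}\label{Arep}
\Hom(F,\cA)=c(F)^\vee.
\end{equation}
It lives on the neutral component, so the sign correction does not affect it. From here to the end of the section we work at a point.

\subsection{A finite-dimensional formula}

The following reduction is modeled on Raskin's adolescent Whittaker construction \cite{Ra}. Let $I^u\subset I\subset\fL^+G$ be the preimages of $N\subset B$, and put $J=t^{-\rho}I^ut^\rho$. We have $J=J^+J^-$, where
\[ J^+=t^{-\rho}N[[t]]t^\rho,\qquad J^-=J\cap B^-[[t]]. \]
The character $\chi$ extends from $J^+$ to $J$, trivially on $J^-$. The orbit $O$ of the base point under $J$ is an affine space, closed in $S^0$. Its dimension $h$ is the sum of the heights of the positive roots of $G$.

\begin{lemma}\label{finite}
For $F\in\Sph_G$, restriction gives an isomorphism $c(F)\to\Gamma_c(O\cap\{\psi\ge0\},F)$.
\end{lemma}

\begin{proof}
Stratify by the orbits $Jt^\nu$. If $\nu$ is dominant, then $J^-$ fixes $t^\nu$. So the orbit lies in $S^\nu$, and it misses $S^0$ unless $\nu=0$.

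Suppose that $\nu$ is not dominant, and put $Z=Jt^\nu\cap S^0\cap\{\psi\ge0\}$. We must show that $\Gamma_c(Z,F)=0$. Replace $J=J^+J^-$ by its quotient by a deep congruence subgroup. Since $F$ is $J^-$-equivariant, the change of variables $z=by$ gives
\[ \Gamma_c(J^-)\otimes\Gamma_c(Z,F)=\Gamma_c\bigl(\{(b,y)\in J^-\times Jt^\nu: by\in Z\},F(y)\bigr). \]
So it suffices to show, for each $y$, that $\Sigma=\{b\in J^-:by\in Z\}$ has no compactly supported cohomology. Multiplication identifies $J^+\times\Sigma$ with
\[ \{u\in J:\ uy\in S^0,\ \psi(uy)-\psi(u)\ge0\}. \]
The stabilizer of $y$ in $J$ contains a one-parameter subgroup on which $\psi$ is nonzero. We conclude by applying $(*)$ to its action by right translation.
\end{proof}

We can make this formula algebraic by using Laumon's kernel \cite{La}. Let $\phi$ be the $*$-extension to $\CC$ of the constant sheaf on $\CC\setminus\{-1\}$. It is the cone of $\delta_{-1}[-2]\to\ZZ_\CC$. This map factors through the extension by zero of the constant sheaf on $\{\operatorname{Re}<0\}$. By $T$-equivariance, $\chi_!(F|_O)$ is constant on that half-plane. Hence, naturally in $F$,
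\begin{equation}\label{laumon}
c(F)\simeq\Gamma_c(O,F\otimes\chi^*\phi).
\end{equation}

\subsection{Proof of Theorem \ref{whit}}

We begin with (ii). Let $P$ be obtained from the constant sheaf $\ZZ[h]$ on $O\cap\{\chi\ne-1\}$ by $!$-extension to $O$, followed by $*$-extension to $\Gr$. It is equivariant for the pro-unipotent group $K=J\cap\fL^+G$. By \eqref{Arep}, \eqref{laumon} and Verdier duality, $\cA$ is the $*$-averaging of $P[h]$ from $K$ to $\fL^+G$. In particular, $\cA$ belongs to $\Sph_G$.

Now take coefficients in $\FF_\ell$. Both embeddings used to define $P$ are affine, so $P$ is perverse. The averaging is the pushforward of the twisted product $\FF_\ell\mathbin{\widetilde\boxtimes}P[h]$ along
\[ \fL^+G\times^K\Gr\simeq(\fL^+G/K)\times\Gr\longrightarrow(G/B)\times\Gr\longrightarrow\Gr. \]
Put $n=\dim G/B$. The first arrow is a fibration with fiber $I/K$, which is an affine variety of dimension $r+h$. So the twisted product lies in perverse degree $(n+r+h)-h=n+r$.

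The first pushforward is right t-exact by Artin's theorem \cite[\S4.1]{BBD}. The second raises perverse degrees by at most $n$. This gives the bound $2n+r=d$.

It suffices to prove (i) for $V=\Delta_\lambda$. The case $\lambda=0$ is clear. For $\lambda\ne0$ we must show that the perfect complex $c(\cJ_\lambda)$ vanishes, and we can check this modulo each prime $\ell$. Only the neutral component matters, so we may assume that $G$ is adjoint.

We use the following result \cite[Theorem 3.9 and its proof]{BGMRR}; Betti versions appear in \cite{Sa} and \cite[\S5]{Tay}. Work over $\overline\FF_p$, with coefficients in a finite field of characteristic $\ell\neq p$ containing the $p$th roots of unity. Let $\mathcal L$ be an Artin--Schreier sheaf. Let $\mathcal W_\lambda$ be the perverse $!$-extension of the rank one $(I^u,\mathcal L)$-equivariant local system on $I^ut^{\lambda+\rho}$. Then
\[ \mathcal W_0\star\cJ_\lambda\simeq\mathcal W_\lambda. \]

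Take the stalk at $t^\rho$, and note that inversion on the loop group exchanges $\cJ_\lambda$ and $\cJ_{-w_0\lambda}$. For $\lambda\ne0$ and $M=\chi_!(\cJ_\lambda|_O)$, we obtain $\Gamma_c(\mathbb A^1,M\otimes\mathcal L)=0$.

The complex $M$ is equivariant for scaling, so its Fourier transform is supported at $0$. Hence $M$ is constant, and $\Gamma_c(\mathbb A^1,M\otimes\phi)=0$. Thus the \'etale analogue of \eqref{laumon} vanishes for every $p\ne\ell$. By generic base change and the comparison theorem \cite[\S6.1]{BBD}, it vanishes over $\CC$. \qed

\section{Construction of the derived Satake functor}

In this section we describe the spectral category, construct the functor, and set up the cohomology groups which will be used to study it.

\subsection{The spectral category}

Let $p:\Omega\dG/\dG\to B\dG$ be the projection, and put $\cB=p_*\cO$. Then $H^{-i}(\cB)=\bigwedge^i\dg^*$, compatibly with products and with change of coefficients. The following is a variant of computations in \cite{BFN,BNP}.

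\begin{proposition}\label{center}
There is an equivalence $Z_{\EE_2}(\Rep(\dG))\simeq\Coh(\Omega\dG/\dG)$. Under it, acting on the unit of $\Rep(\dG)$ is the functor $p_*$. The canonical functor from $\Rep(\dG)$ to its center equips a representation with the action of $\cB$ through the augmentation, and convolution with its values is the tensor product.
\end{proposition}

\begin{proof}
The center consists of the endofunctors which are linear over the factorization homology along $S^1$; see \cite[Theorem 5.3.1.30]{HA} and \cite{Fr}.

Put $\sR=\Ind(\Rep(\dG))$. By rigidity and the Barr--Beck theorem, $\sR$ is the category of $\cO(\dG)$-modules in $\sR\otimes\sR$. So
\[ \textstyle\int_{S^1}\sR=\sR\otimes_{\sR\otimes\sR}\sR \]
is the category of modules in $\sR$ over $\cO(\dG)$, with the conjugation action. It acts on $\sR$ through evaluation at $1$. Its linear continuous endofunctors of $\sR$ are therefore the modules in $\sR$ over $\ZZ\otimes_{\cO(\dG)}\ZZ$.

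Such a module acts by tensoring with its underlying object. So it preserves $\Rep(\dG)$ exactly when that object lies in $\Rep(\dG)$.

Finally, the functor $\sR\to\mathsf{QCoh}(B\dG)$ is monoidal and t-exact, and it is an equivalence on objects bounded below. Our algebra is connective and maps to $\cB$. So its bounded modules are the bounded $\cB$-modules in $\mathsf{QCoh}(B\dG)$. The remaining assertions are visible from this description.
\end{proof}

The functor $p_*$ has left adjoint $V\mapsto V\otimes\cB$ and right adjoint $V\mapsto V\otimes\cB^\vee$.

\subsection{The functor}

Let $\Whit$ be the thick subcategory of $\cA$-modules in $\Sph_G$ generated by the free modules. It is a factorization category, and the monoidal factorization category $\Sph_G$ acts on it. Acting on the unit gives a morphism of factorization categories $\Av:\Sph_G\to\Whit$.

The composite $\Av\circ\,\iota$ is an equivalence. Indeed, it is fully faithful by Theorem \ref{whit}(i) and the rigidity of $\Rep(\dG)$, and its image generates the target. We use it to identify $\Whit$ with $\Rep(\dG)$. The universal property of the center then gives a morphism of monoidal factorization categories
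\[ \Sat_G:\Sph_G\longrightarrow\fZ(\Rep(\dG)). \]

By construction, $p_*\Sat_G=\Av$, and $\Sat_G\circ\,\iota$ is the canonical functor. Since $\Av$ is the identity on hearts, $\Av$ and $\Sat_G$ are t-exact. The right adjoint of $\Av$ is $V\mapsto\iota V\star\cA$.

\begin{theorem}\label{equiv}
The functor $\Sat_G$ is an equivalence.
\end{theorem}

This can be checked on a fiber, so from now on $X=\CC$. The proof occupies \S\S\ref{s:lead}--\ref{s:proof}.

\subsection{Cohomology}

Let $k$ be $\QQ$ or $\FF_\ell$. For $F\in\Sph_G$, put
\[ \HH(F)=H^*(\Av(F)\otimes k). \]
This is the graded representation which corresponds to the perverse cohomology of $F\otimes k$. The functor $\HH$ is braided monoidal.

The algebra $\bigwedge^*\dg_k^*$ acts on $\HH(F)$ through $\Sat_G$. We write $\partial_\xi$ for the operator of degree $-1$ defined by $\xi\in\dg_k^*$. We identify $\dt_k^*$ with the zero weight space of $\dg_k^*$.

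\section{Leading terms}\label{s:lead}

The aim of this section is the following result, which replaces the reduction to a torus in \cite{CR}.

\subsection{Statement}

\begin{proposition}\label{faithful}
There is an object $F\in\Sph_G$ such that $\partial_\xi$ is nonzero on $\HH(F)$ for every nonzero $\xi\in\dt_k^*$.
\end{proposition}

Let $V,F$ be objects in a monoidal factorization category on $\CC$. The fusion of $V$ near $y\ne0$ with $F$ near $0$ is isomorphic to both $V\star F$ and $F\star V$. So we have isomorphisms
\[ \sigma_y:V\star F\longrightarrow F\star V. \]
As $y$ goes around the unit circle, they trace out a loop. This loop defines a morphism
\[ \theta_{V,F}:V\star F\longrightarrow V\star F[-1]. \]
The morphism $\theta$ is natural in $F$, and it is preserved by $\Sat_G$. It is a derivation in $F$, because $\sigma_y$ is multiplicative in $F$. It vanishes if both objects come from the symmetric monoidal category $\Rep(\dG)$. We compute it on each side.

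\subsection{The spectral side}

\begin{lemma}\label{spectheta}
For a torsion-free representation $V$, there is an invariant element $\sum u_a\otimes\xi_a$ of $\End(V)\otimes\dg^*$ with the following property. For every $F\in\Sph_G$, the map $\theta_{\iota V,F}$ acts on $V\otimes\HH(F)$ by $\sum u_a\otimes\partial_{\xi_a}$.
\end{lemma}

\begin{proof}
We prove this for all $M\in\Coh(\Omega\dG/\dG)$. The map $\theta_{V,\cB}$ is an endomorphism of degree $-1$ of the free module $V\otimes\cB$. On cohomology it is multiplication by an invariant element of $\End(V)\otimes H^{-1}(\cB)$.

By the derivation property, the same formula holds for $W\otimes\cB$ with $W\in\Rep(\dG)$. The map $p_*M\otimes\cB\to M$ is surjective on cohomology with coefficients in $k$. So the formula holds for $M$ by naturality.
\end{proof}

\subsection{The geometric side}

The torus $T$ fixes $t^\mu$. Hence $H_1(T)=\bX$ acts on the stalk of any equivariant complex at $t^\mu$, by operators of degree $-1$.

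\begin{lemma}\label{geomtheta}
Let $\lambda\ne0$ and $\mu$ be dominant. Let $V=\cJ_\lambda$, and let $F$ be supported on $\overline{\Gr}{}^\mu$. Then $\theta_{V,F}$ acts on the stalk
\[ (V\star F)_{t^{\lambda+\mu}}=V_{t^\lambda}\otimes F_{t^\mu} \]
by $\pm1\otimes\lambda$.
\end{lemma}

\begin{proof}
Take $U=\CC$, and put
\[ M'(\cK)=E(V;\cK)\star i_0F,\qquad M''(\cK)=i_0F\star E(V;\cK). \]
If $\cK$ is supported in a disc which does not contain $0$, then both objects are identified with the fusion product.

Subdivide the unit circle into arcs. Let $\cK$ run through the constant sheaves on the closed arcs and on their endpoints. We get isomorphisms $M'(\cK)\simeq M''(\cK)$, compatible with restriction from arcs to endpoints. These restriction maps become invertible in $\Sph_G(U)$, and the resulting loop of isomorphisms is $\sigma$.

Consider the subspace
\[ Y=\{(t-y)^\lambda t^\mu:\ y\in\CC\}\subset\Gr(U). \]
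A point of $Y$ decomposes in exactly one way into modifications bounded by $\lambda$ and $\mu$, in either order. So the restrictions of $M'(\cK)$ and $M''(\cK)$ to $Y\simeq\CC$ are both $\cK\otimes V_{t^\lambda}\otimes F_{t^\mu}$. The two identifications come from the two orderings of the factors $(t-y)^\lambda$ and $t^\mu$.

By \eqref{cylformula}, the natural maps
\[ \Gamma(Y,M)\longleftarrow\Gamma(Y,\Cyl M)\longrightarrow\Sp(M)_{t^{\lambda+\mu}} \]
are isomorphisms for $M=M'(\cK)$ and $M=M''(\cK)$. We may therefore compute the loop on the stalks along $Y$, over $|y|=1$.

Near $0$, the loop $(t-y)^\lambda$ belongs to $T[[t]]$. The first identification absorbs it on the left of $t^\mu$, and the second absorbs it on the right. So they differ by the automorphism $(t-y)^\lambda$ of the point $t^\mu$ of $\fL^+G\backslash\Gr$. Similarly, near $y$ they differ by the automorphism $t^\mu\in T[[t-y]]$ of the point $(t-y)^\lambda$.

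As $y$ goes around the circle, these automorphisms trace out the classes $\lambda$ and $\mu$ in $\pi_1(T)$. The class $\mu$ acts by zero on $V_{t^\lambda}$, because that stalk lies in a single degree.
\end{proof}

\subsection{Proof of Proposition \ref{faithful}}

Let $\mu$ be regular dominant. The stabilizer of $t^\mu$ in $\fL^+G$ is an extension of $T$ by a pro-unipotent group. Let $F$ be the $!$-extension of the equivariant complex on $\Gr^\mu$ whose stalk is $C^*(T)$, with the translation action.

The weight space $\HH(F)_\mu$ is a shift of $H^*(T;k)$. The $r$-dimensional space $H_1(T;k)$ acts faithfully on it.

Apply Lemma \ref{spectheta} to $V=\Delta_\lambda$, and restrict to the weight $\lambda+\mu$. There $\theta$ acts by $1\otimes\partial_\xi$, where $\xi\in\dt^*$ is the diagonal matrix coefficient of $\sum u_a\otimes\xi_a$ at the highest weight vector. By Lemma \ref{geomtheta}, this operator is $\pm\lambda$.

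The dominant coweights span $\bX$. So the image of $\dt_k^*$ in $\End(\HH(F)_\mu)$ has dimension at least $r=\dim\dt_k^*$. \qed

\section{The equivalence}\label{s:proof}

We now determine $\Sat_G(\cA)$, and deduce Theorems \ref{equiv} and \ref{main}.

\subsection{Operations}

The right adjoint of $\Av$ is left t-exact, and $\Av$ is the identity on hearts. So $\cA$ and $\cA\otimes\FF_\ell$ are coconnective, and their zeroth perverse cohomology sheaves are generated by the unit. Together with Theorem \ref{whit}(ii), this shows that $\HH(\cA)$ is a graded algebra in degrees $[0,d]$, with $\HH^0(\cA)=k$. The case $k=\QQ$ follows from the others.

Let $\epsilon:\HH(\cA)\to k$ be the map induced by the counit. It is the projection to degree zero. Put $\fa_k=\HH^1(\cA)$.

An \emph{operation} is a natural endomorphism $\partial$ of $\HH$ of degree $-1$, such that $\partial_{\iota V\star F}=1\otimes\partial_F$ for all $V\in\Rep(\dG)$. We use the Koszul sign rule. Each $\partial_\xi$ is an operation.

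\begin{lemma}\label{ops}
The map $\partial\mapsto\epsilon\circ\partial_\cA$ is a bijection from operations to $\fa_k^*$. Every operation satisfies the Leibniz rule on $\HH(F\star F')=\HH(F)\otimes\HH(F')$.
\end{lemma}

\begin{proof}
The unit $F\to\iota(\Av F)\star\cA$ induces a map
\[ u:\HH(F)\longrightarrow\HH(F)\otimes\HH(\cA). \]
The triangle identities give $(1\otimes\epsilon)u=\mathrm{id}$, and also $(\epsilon\otimes1)u=\mathrm{id}$ when $F=\cA$.

By the first identity, any operation satisfies $\partial_F=(1\otimes\epsilon\partial_\cA)u$. Conversely, for $\eta\in\fa_k^*$, the map $(1\otimes\eta)u$ is an operation. Its functional is $\eta$ by the second identity.

Both sides of the Leibniz rule are natural in each variable. Using the braiding, they are also $\Rep(\dG)$-linear in each variable. By the same argument with $u\otimes u$, it suffices to compare them for $F=F'=\cA$, after applying $\epsilon\otimes\epsilon$. This only involves
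\[ \HH^1(\cA\star\cA)=(\fa_k\otimes1)\oplus(1\otimes\fa_k). \]
There the rule follows from naturality for the two maps $\cA\to\cA\star\cA$ given by the unit.
\end{proof}

\begin{lemma}\label{hopf}
We have $\dim\fa_k\le d$. If equality holds, then every element of $\HH(\cA)$ which is killed by all operations has degree zero.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_m$ be a basis of $\fa_k$, with dual operations $\partial_1,\dots,\partial_m$. By Lemma \ref{ops} and naturality for $\cA\star\cA\to\cA$, these are derivations of $\HH(\cA)$, and $\partial_iy_j=\delta_{ij}$.

Let $x\ne0$ be homogeneous and killed by every $\partial_i$. Then
\begin{equation}\label{free}
\partial_m\cdots\partial_1(y_1\cdots y_m\,x)=x.
\end{equation}
So $y_1\cdots y_m\,x\ne0$, and hence $m+\deg x\le d$. Taking $x=1$ gives the first assertion, and the second follows as well.
\end{proof}

\subsection{Degree one}

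Let $\fa=H^1(\Av\cA)$, a representation of $\dG$ over $\ZZ$. The action of $H^{-1}(\cB)$ gives a pairing $\dg^*\otimes\fa\to H^0(\Av\cA)=\ZZ$. Hence we have an equivariant map $\beta:\fa\to\dg$. In the same way we have $\beta_k:\fa_k\to\dg_k$, whose transpose is $\xi\mapsto\epsilon\partial_\xi$.

\begin{proposition}\label{degone}
The map $\beta_k$ is an isomorphism for every prime field $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: the lattice $\fa$.} By Proposition \ref{faithful} and Lemma \ref{ops}, the transpose of $\beta_k$ is injective on $\dt_k^*$. So the image of $\beta_k$ contains $\dt_k$. For $k=\QQ$, the subrepresentation generated by $\dt_k$ is all of $\dg_k$. By Lemma \ref{hopf}, $\beta_\QQ$ is then an isomorphism.

Since $\HH^0(\cA)=k$ for every $k$, the universal coefficient theorem shows that $\fa$ is torsion-free. So $\fa$ has rank $d$. The injection $\fa\otimes k\to\fa_k$ is then bijective, again by Lemma \ref{hopf}.

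Thus $\beta$ identifies $\fa$ with a $\dG$-stable sublattice of finite index in $\dg$. It contains $\dt$, since its zero weight space surjects onto $\dt$ modulo every prime. In a Chevalley basis,
\[ \fa=\dt\oplus\bigoplus_{\gamma\in\check\Phi}n_\gamma\ZZ e_\gamma,\qquad n_\gamma\ge1. \]
For $z\in\dt=\Hom(\bX,\ZZ)$ we have $[e_\gamma,z]=-\langle\gamma,z\rangle e_\gamma$. So $\gamma/n_\gamma\in\bX$. Pairing with the coroot of $\gamma$ gives $n_\gamma\in\{1,2\}$. It remains to exclude $n_\gamma=2$.

\emph{Step 2: invariants modulo $2$.} Let $k=\FF_2$. Theorem \ref{whit}(i) gives $\Ext^i(\delta,\cA\otimes k)=H^i(\dG,k)=0$ for $i>0$. The triangle
\[ \delta\otimes k\longrightarrow\cA\otimes k\longrightarrow\tau^{\ge1}(\cA\otimes k) \]
therefore yields
\[ \fa_k^{\dG}\simeq\Ext^2(\delta,\delta\otimes k)=H^2(BG;k)=\Hom(\bX/\ZZ\check\Phi,k). \]

On the other hand, an invariant vector of $\fa_k$ has weight zero, so it is an element $z\in\Hom(\bX,k)$. It is killed by every $e_\gamma$, which means that $\langle\gamma/n_\gamma,z\rangle=0$ for all $\gamma$. In particular, $z$ vanishes on $\check\Phi$. Comparing dimensions, we conclude that \emph{every} homomorphism $\bX/\ZZ\check\Phi\to k$ vanishes on every $\gamma/n_\gamma$.

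\emph{Step 3: conclusion.} Suppose $n_\gamma=2$. Then $\gamma$ pairs evenly with every coroot. So it is a long root in a component of type $C_m$, with $m\ge1$.

In standard coordinates, write $\gamma=2\varepsilon_1$. Let $z$ be the sum of the coroots of $2\varepsilon_1,\dots,2\varepsilon_m$. Then $z$ pairs evenly with every root, while $\langle\gamma/2,z\rangle=1$. This contradicts Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{equiv}}

The counit $\Av(\cA)\to\ZZ$ corresponds by adjunction to a map of $\cB$-modules
\[ f:\Sat_G(\cA)\longrightarrow\cB^\vee. \]
We claim that $f$ is an isomorphism. Its cone is a perfect complex over $\ZZ$, so we can check this on cohomology with coefficients in each $k=\FF_\ell$. There $f$ is a map of $\bigwedge^*\dg_k^*$-modules
\[ \HH(\cA)\longrightarrow\bigl(\textstyle\bigwedge^*\dg_k^*\bigr)^*, \]
and it is bijective in degree zero.

By Proposition \ref{degone}, every operation has the form $\partial_\xi$. A nonzero element of least degree in the kernel of $f$ would be killed by all operations. This contradicts Lemma \ref{hopf}, so $f$ is injective.

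By \eqref{free} with $x=1$, the image of $y_1\cdots y_d$ is a nonzero element of top degree. Such an element generates the target. So $f$ is surjective, and the claim is proved.

Let $D(F,F')$ be the fiber of $\Hom(F,F')\to\Hom(\Sat_GF,\Sat_GF')$. If $F'=\iota V\star\cA$, then $\Sat_GF'=V\otimes\cB^\vee$ by the claim. Both complexes are then identified with $\Hom(\Av F,V)$, so $D(F,F')=0$.

For general $F'$, let $F'_1$ be the cone of the unit $F'\to\iota(\Av F')\star\cA$. Then
\[ D(F,F')=D(F,F'_1)[-1]. \]
The unit splits after applying $\Av$, so $\Av F'_1\simeq\Av F'\otimes\tau^{\ge1}\Av\cA$. The cohomology of $\Av\cA\simeq\cB^\vee$ is torsion-free. So if $F'$ lies in degrees $\ge n$, then $F'_1$ lies in degrees $\ge n+1$.

We iterate this and use the t-exactness of $\Sat_G$. It follows that $D(F,F')$ lies in arbitrarily high degrees, and hence vanishes. Thus $\Sat_G$ is fully faithful. It is essentially surjective because the heart of $\Coh(\Omega\dG/\dG)$ is the heart of $\Rep(\dG)$. \qed

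\subsection{Other coefficients}\label{ss:coeff}

Now let $\Lambda$ be any noetherian ring of finite global dimension. The constructions of \S\ref{s:fusion} and the proof of Proposition \ref{center} apply over $\Lambda$.

Consider the three categories $\Sph_G$, $\Rep(\dG)$ and $\Coh(\Omega\dG/\dG)$ over $\Lambda$. Each has a bounded t-structure with the same heart, so each is generated by the Weyl modules. The complexes of morphisms between these generators are obtained from those over $\ZZ$ by tensoring with $\Lambda$. To see this, use a two-term free resolution of the abelian group $\Lambda$, and the fact that these complexes commute with direct sums which are bounded below.

So each category is the extension of scalars of its integral form. The same holds for the action of the center on $\Rep(\dG)$. Extending scalars in Theorem \ref{equiv} proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
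By Theorem \ref{main},
\[ \Hom_{\Sph_G}(V,V')=\Hom_{\dG}(V,V'\otimes A), \]
where $A$ is the complex of representations $\End_\cB(\Lambda)$. There is an equivariant spectral sequence from $\Ext_{\bigwedge^*\dg^*}(\Lambda,\Lambda)$ to $H^*(A)$. It is concentrated in even total degrees, so it degenerates. Hence $H^{2j}(A)=\Sym^j\dg$, and the odd cohomology of $A$ vanishes.

The Postnikov filtration of $A$ gives the required spectral sequence. For $V=V'=\Lambda$, its abutment is $\Ext^*(\delta,\delta)=H^*(BG;\Lambda)$.
\end{proof}

\end{document}
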